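\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmarginratio=1:1]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\let\eps\varepsilon
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Periodic and random media in a constant electric field]{On the spectrum of periodic and random Schr\"odinger operators in a constant electric field in any dimension}
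\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the spectral type of
\[
-\Delta-F\cdot x+V\qquad\text{in } L^2(\R^d),
\]
in every dimension and for every $F\neq0$, for two classes of potentials with two bounded derivatives. If $V$ is periodic or almost periodic, the spectrum is $\R$ and is purely absolutely continuous. If $V$ is a stationary random potential with finite range of dependence, such as an Anderson potential, the same holds almost surely. The field may be arbitrarily weak and the potential arbitrarily strong. In both cases we also prove that every state is uniformly accelerated: its momentum is asymptotic to $Ft$ and its position to $Ft^2$.
\end{abstract}

\maketitle

\section{Introduction and main results}

The subject of this paper is the operator
\begin{equation}\label{eq:H}
H=-\Delta-F\cdot x+V(x)\qquad\text{in }L^2(\R^d),
\end{equation}
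where $F\in\R^d\setminus\{0\}$ and $V$ is real and does not decay. It describes an electron in a solid placed in a constant electric field. We ask whether the medium can hold the electron back, either by producing singular spectrum or by slowing its acceleration.

For $d=1$ the answer depends on the regularity of $V$. Bentosela, Carmona, Duclos, Simon, Souillard, and Weder~\cite{B6} proved in 1983 that the spectrum is purely absolutely continuous if $V$ has two bounded derivatives. For an array of $\delta$-interactions with centered random couplings of variance $\lambda^2$, Frank and Larson~\cite{FL} found instead a transition from pure point to singular continuous spectrum at $F=\lambda^2/2$. For the periodic array they proved absolute continuity off a discrete set when $F\in\pi^2\mathbb{Q}$.

These results rest on ODE methods, or on a compactness property that fails for $d\geq2$. In higher dimensions a positive commutator gives absolute continuity when $\|\nabla V\|_\infty<|F|$. In a solid, however, the internal forces are far stronger than the applied one. In that regime we know of no result that determines the spectral type for a non-separable periodic potential or for an Anderson potential, however smooth. Here we settle both cases under the smoothness assumption of~\cite{B6}. We write $p=-i\nabla$.

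\begin{theorem}\label{thm:per}
Let $d\geq1$ and let $V\in W^{2,\infty}(\R^d)$ be periodic or, more generally, almost periodic in the sense of Bohr. Then, for every $F\neq0$,
\begin{equation}\label{eq:spec}
\sigma_{ac}(H)=\R,\qquad \sigma_{sc}(H)=\emptyset,\qquad \sigma_{pp}(H)=\emptyset .
\end{equation}
Moreover, for every Schwartz function $\psi$,
\begin{equation}\label{eq:acc}
\lim_{t\to\pm\infty}\Bigl\|\Bigl(\frac{p}{t}-F\Bigr)e^{-itH}\psi\Bigr\|=\lim_{t\to\pm\infty}\Bigl\|\Bigl(\frac{x}{t^2}-F\Bigr)e^{-itH}\psi\Bigr\|=0 .
\end{equation}
\end{theorem}

\begin{remark}
We comment on the scope of the theorem.
\begin{enumerate}
\item No arithmetic condition is imposed on the size of $F$, on its direction, or on the frequencies of $V$.
\item The conclusions also hold for finitely many electrons in such a crystal which interact through $W^{2,\infty}$ pair potentials vanishing at infinity; see Theorem~\ref{thm:gen}.
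\item We use the two derivatives of $V$. Discontinuous potentials and the $\delta$-interactions of~\cite{FL} are not covered.
\end{enumerate}
\end{remark}

\subsection{The random model}
Let $(\Omega,\mathcal F,\PP)$ be a probability space and $(\omega,x)\mapsto V_\omega(x)$ a real measurable function such that
\begin{enumerate}
\item[(i)] $\sup_\omega\|V_\omega\|_{W^{2,\infty}}<\infty$,
\item[(ii)] there is a measure preserving action $\vartheta$ of a full rank lattice $\Lambda\subset\R^d$ on $\Omega$ with $V_{\vartheta_n\omega}=V_\omega(\,\cdot-n)$, and
\item[(iii)] for some $r_0$, the restrictions of $V_\omega$ to any two sets at distance at least $r_0$ are independent.
\end{enumerate}
The main example is the Anderson potential
\[
V_\omega(x)=V_{\rm per}(x)+\sum_{n\in\Lambda}g_n(\omega)u(x-n),
\]
where $V_{\rm per}\in C^2$ is $\Lambda$-periodic, $u\in C^2_c$, and the $g_n$ are bounded i.i.d.\ random variables. The function $u$ may change sign and the law of $g_n$ may be Bernoulli. Random displacement models are also included.

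\begin{theorem}\label{thm:ran}
Let $d\geq1$ and let $V_\omega$ satisfy {\rm(i)--(iii)}. Almost surely,~\eqref{eq:spec} holds for all $F\neq0$ simultaneously. For each $F\neq0$, almost surely~\eqref{eq:acc} holds for every Schwartz function $\psi$.
\end{theorem}

At $F=0$ the standard Anderson models are localized near the bottom of the spectrum in all dimensions; see~\cite{BK} for the Bernoulli case. By Theorem~\ref{thm:ran} an arbitrarily weak field destroys localization completely, at any strength of the disorder. By~\eqref{eq:acc} the disorder does not produce a finite drift velocity either.

\subsection{Strategy of proof}
Take $F=e_1$, so that $i[H,p_1]=1-\partial_1V$. For $d=1$ the term $\partial_1V$ is compact after localization in energy. For $d\geq2$ this fails for three reasons. First, slow particles occupy a neighborhood of a whole hyperplane. Second, a fast particle moving between crystal planes does not average the potential. Third, a random potential has arbitrarily large atypical regions.

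We study $H$ together with its conjugates $e^{\tau x_1}He^{-\tau x_1}$. For large $\tau$ the field alone gives a Carleman estimate, valid for any bounded potential. For the remaining $\tau>0$ we need a Carleman estimate, and for $\tau=0$ a Mourre estimate, but only at high momentum. There a gauge transformation replaces $V$ by its average along the direction of motion, which is a potential in $d-1$ variables. This permits an induction on the dimension (Section~\ref{sec:high}).

In Section~\ref{sec:weight} we join the three estimates by a weight $e^\phi\leq1$ whose logarithmic slope in $x_1$ decreases slowly from a large value to zero. The region of large slope widens in the transverse directions and contains all places where averaging fails. No compact error term occurs.

The weight tends to zero along the hyperplane, so the resulting estimate does not prevent a particle from traveling along it forever. In the random model we exclude this by an ergodic theorem for the trace per unit volume (Section~\ref{sec:ran}).

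\subsection{Reduction to averages along lines}
The spectral statements above follow from a deterministic criterion. For a unit vector $\theta$ and $L\geq1$ set
\[
[V]_{\theta,L}(x)=\frac1L\int_0^LV(x+t\theta)\,dt .
\]
Let $\cM_d$ be the space of real $V\in W^{2,\infty}(\R^d)$ such that, for each $\theta$, the averages $[V]_{\theta,L}$ converge uniformly on $\R^d$ as $L\to\infty$. We call the limit $V^\theta$. No uniformity in $\theta$ is required. Let $\cN_d$ be the space of real $W\in W^{2,\infty}(\R^d)$ such that
\[
\lim_{L\to\infty}\ \sup_{|\theta|=1}\ \sup_{|x|\leq L^k}\bigl|[W]_{\theta,L}(x)\bigr|=0\qquad\text{for every }k .
\]

\begin{theorem}\label{thm:gen}
Let $F\neq0$ and $V=V_0+W$ with $V_0\in\cM_d$ and $W\in\cN_d$. Then~\eqref{eq:spec} holds. For every compact $\cK\subset\R^d$ and $E_0>0$ there is a $C$ such that
\begin{equation}\label{eq:smooth}
\|\1_\cK u\|^2\leq C\|u\|\,\|(H-E)u\|\qquad\text{for all }u\in D(H),\ |E|\leq E_0 .
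\end{equation}
If $W=0$, then~\eqref{eq:acc} holds as well.
\end{theorem}

Uniform convergence of the line averages is clear for trigonometric polynomials and is preserved under uniform limits. Hence $\cM_d$ contains the potentials of Theorem~\ref{thm:per}, and that theorem is a special case of Theorem~\ref{thm:gen}. The space $\cM_d$ also contains $v(\pi x)$ whenever $\pi$ is linear and $v\in W^{2,\infty}$ vanishes at infinity, which covers pair interactions. We do not know whether~\eqref{eq:spec} holds for every $V\in W^{2,\infty}$ when $d\geq2$.

\subsection{Historical remarks \& related work}
For $d=1$ the role of regularity has been studied in detail. Absolutely continuous spectrum persists for many rough potentials~\cite{CK,Pe}. It disappears for $\delta'$-arrays~\cite{AEL}, and for random $\delta$-arrays and white noise~\cite{DSS,Mi,FL}. The acceleration of fast electrons in a one-dimensional crystal is studied in~\cite{ABDN}. We refer to~\cite{FL} for the physics literature.

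For $d\geq2$ the theory begins with~\cite{AH,He,Ya}; see~\cite{AIIS} for a recent account. It requires decay of the potential, or of its derivatives, in the direction of the field. The closest predecessor of our work is the paper of Herbst, M\o ller, and Skibsted~\cite{HMS} on the absence of singular spectrum for $N$-body Stark Hamiltonians with decaying pair potentials. For the lattice Anderson model without a field, the preprint~\cite{OA} announces an interval of absolutely continuous spectrum at weak disorder for $d\geq3$. That is a different problem and we make no use of it.

Several of our tools have well-known sources. Positive commutator estimates localized in energy are due to Mourre~\cite{Mo}. Their combination with exponential weights and with an induction over subsystems comes from $N$-body theory~\cite{FH,HMS}. The bounded multiplier in Section~\ref{sec:weight} is that of the weighted Mourre theory of Gol\'enia--Jecko and G\'erard~\cite{GJ,Ge}. Carleman weights that level off at infinity were used for resolvent bounds by Burq and Datchev~\cite{Bu,Da}. The gauge transformation in Section~\ref{sec:high} is the eikonal approximation.

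\section{Preliminaries \& Notation}

We write $\langle t\rangle=(1+|t|^2)^{1/2}$, and inner products are antilinear in the first argument. All our assumptions are invariant under rotations, dilations, and multiplication of $V$ by a constant. We therefore assume from now on that $F=e_1$, and write $x=(x_1,y)$.

We compute on $\cD=\{v\in H^2(\R^d):|x|v\in L^2\}$. The space $C_c^\infty$ is dense in $\cD$ and is a core for $H$~\cite{AH}. Estimates that involve only $H$ and bounded operators thus extend from $C_c^\infty$ to $D(H)$.

For $\tau\geq0$ let
\[
H_\tau=H+2i\tau p_1=e^{\tau x_1}(H+\tau^2)e^{-\tau x_1}.
\]
Since $i[H,p_1]=1-\partial_1V$, we have for $E\in\R$ and $v\in\cD$
\begin{equation}\label{eq:square}
\|(H_\tau-E)v\|^2=\|(H-E)v\|^2+4\tau^2\|p_1v\|^2+2\tau\langle v,(1-\partial_1V)v\rangle .
\end{equation}

\begin{lemma}\label{lem:large}
If $2\tau\geq(1+\|V\|_\infty)^2$, then $\|v\|\leq\|(H_\tau-E)v\|$ for all $E\in\R$ and $v\in\cD$.
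\end{lemma}

\begin{proof}
By~\eqref{eq:square} for the zero potential, $\|(H_\tau-V-E)v\|\geq\sqrt{2\tau}\,\|v\|$.
\end{proof}

Our induction concerns two properties of a potential $V$. In both, the constant is to be uniform in $E\in\R$ and $v\in\cD$.
\begin{enumerate}
\item[(C)] For all $0<\tau_0<\tau_1$ there is a $C$ with $\|v\|\leq C\|(H_\tau-E)v\|$ for $\tau\in[\tau_0,\tau_1]$.
\item[(M)] For all $\delta>0$ there is a $C$ with $|\langle v,(\partial_1V)v\rangle|\leq\delta\|v\|^2+C\|(H-E)v\|^2$.
\end{enumerate}
The constants do not change when $V$ is translated, because a translation only shifts $E$. By~\eqref{eq:square}, a bound $\|v\|\lesssim\|(H_\tau-E)v\|$ with $\tau>0$ implies the same bound for $\|p_1v\|$. It then persists for nearby $\tau$, so it suffices to verify (C) for each fixed $\tau>0$.

If $\hat v$ is supported in $\{|p|\leq r\}$ with $r\geq1$, the definition of $H_\tau$ gives
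\begin{equation}\label{eq:shell}
\|(x_1+E)v\|\leq\|(H_\tau-E)v\|+(1+2\tau+\|V\|_\infty)\,r^2\|v\| .
\end{equation}

To localize in momentum, fix a real $\chi\in C_c^\infty(\R^d)$ supported in the unit ball with $\|\chi\|=1$. For $\rho\geq1$ and $\xi\in\R^d$ set $\chi_\xi=\rho^{-d/2}\chi((p-\xi)/\rho)$. Then $\int\chi_\xi^2\,d\xi=1$.

\begin{lemma}\label{lem:ims}
For Lipschitz functions $a(x)$,
\[
\int\|[a,\chi_\xi]v\|^2\,d\xi\lesssim\rho^{-2}\|\nabla a\|_\infty^2\|v\|^2 .
\]
In particular,
\begin{equation}\label{eq:ims}
\int\|(H_\tau-E)\chi_\xi v\|^2\,d\xi\leq2\|(H_\tau-E)v\|^2+C\rho^{-2}\|v\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
The kernel of $\chi_\xi$ is $e^{i\xi\cdot(x-x')}\rho^{d/2}K(\rho(x-x'))$ with a fixed Schwartz function $K$. By Plancherel's theorem in $\xi$ the first integral equals
\[
(2\pi)^d\iint\rho^d|K(\rho(x-x'))|^2\,|a(x)-a(x')|^2\,|v(x')|^2\,dx\,dx' .
\]
This gives the first bound. For the second take $a=V-x_1$.
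\end{proof}

\section{Estimates at high momentum}\label{sec:high}

In this section and the next we make the induction hypothesis
\begin{equation}\label{eq:ind}
d=1,\quad\text{or every potential in $\cM_{d-1}$ has the properties (C) and (M).}
\end{equation}
It is removed in Proposition~\ref{prop:ind}.

\subsection{Reduction of the dimension}
For a function $U$ and $|\xi|\geq1$ write $U_\xi=[U]_{\xi/|\xi|,\sqrt{|\xi|}}$. Given $W\in W^{2,\infty}$ and parameters $\rho,\xi_0\geq1$ and $\eta>0$, set $\Gamma_\xi=|W_\xi|+|\partial_1W_\xi|$ and
\begin{equation}\label{eq:Q}
B_\xi=\begin{cases}\R^d&\text{if }|\xi|<\xi_0,\\ \{x:\Gamma_\xi(x)>\eta\}&\text{if }|\xi|\geq\xi_0,\end{cases}
\qquad Q=\int\chi_\xi\1_{B_\xi}\chi_\xi\,d\xi .
\end{equation}
The operator $Q$ satisfies $0\leq Q\leq1$. It localizes to the part of phase space where the particle is slow or fails to average $W$. The next result says that (C) and (M) hold outside this part.

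\begin{proposition}\label{prop:high}
Let $V=V_0+W$ with $V_0\in\cM_d$ and real $W\in W^{2,\infty}$. Given $\delta>0$ and $0<\tau_0<\tau_1$, there are $C,\rho,\xi_0,\eta$ such that, for all $E\in\R$, $\tau\in[\tau_0,\tau_1]$, and $v\in\cD$,
\begin{align}
\|v\|^2&\leq C\|(H_\tau-E)v\|^2+C\langle v,Qv\rangle,\label{eq:CQ}\\
|\langle v,(\partial_1V)v\rangle|&\leq\delta\|v\|^2+C\|(H-E)v\|^2+C\langle v,Qv\rangle .\label{eq:MQ}
\end{align}
The four constants depend on $W$ only through a bound for $\|W\|_{W^{2,\infty}}$, and they are the same for all translates of $V_0$.
\end{proposition}

\begin{proof}
\emph{Step 1: The averaged operators.} Fix a unit vector $\theta$. The function $V_0^\theta$ belongs to $W^{2,\infty}$ and is constant along $\theta$. Line averages commute with each other and are contractions in $L^\infty$, so the line averages of $V_0^\theta$ are uniformly Cauchy in every direction. Hence $V_0^\theta$, as a function on $\theta^\perp$, belongs to $\cM_{d-1}$.

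With respect to $\R^d=\R\theta\oplus\theta^\perp$,
\[
H^\theta:=p^2-x_1+V_0^\theta=h\otimes1+1\otimes H' .
\]
Here $h=-\partial_t^2-\theta_1t$, and $H'$ has the form~\eqref{eq:H} with potential $V_0^\theta$ and field $F'=e_1-\theta_1\theta$. Also $\partial_1V_0^\theta=F'\cdot\nabla V_0^\theta$. We claim that $V_0^\theta$ has property (M) on $\R^d$. This is trivial if $F'=0$. Otherwise, diagonalize $h$ and apply~\eqref{eq:ind}, after rescaling, in each fiber; the fibers differ only in the value of $E$. If $\theta_1=0$, then $F'=e_1$ and the same argument shows that $V_0^\theta$ has property (C).

Let $U_0=V_0-V_0^\theta$ and $\eps_\theta(\xi)=\|(U_0)_\xi\|_{W^{1,\infty}}$. Then
\begin{equation}\label{eq:eps}
\eps_\theta(\xi)\to0\qquad\text{as }|\xi|\to\infty\text{ and }\xi/|\xi|\to\theta .
\end{equation}
Indeed, cutting a segment of length $L$ into pieces of length $L_0$ gives
\[
\|[U_0]_{\theta',L}\|_\infty\leq\|[U_0]_{\theta,L_0}\|_\infty+CL_0|\theta'-\theta|+CL_0/L,
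\]
and the first term is small for large $L_0$. The gradient is controlled by the elementary inequality
\begin{equation}\label{eq:interp}
|\nabla f(x)|\lesssim r^{-1}\sup_{|x'-x|\leq r}|f(x')|+r\|f\|_{W^{2,\infty}},\qquad r>0 .
\end{equation}

\emph{Step 2: The gauge transformation.} Let $U=V-V_0^\theta$, $|\xi|\geq1$, $L=\sqrt{|\xi|}$, and
\[
S(x)=\frac1{2|\xi|}\int_0^L\Bigl(1-\frac tL\Bigr)U\Bigl(x+t\frac{\xi}{|\xi|}\Bigr)dt .
\]
An integration by parts shows that
\begin{equation}\label{eq:S}
2\xi\cdot\nabla S=U_\xi-U,\qquad\text{and clearly}\qquad\|S\|_{W^{2,\infty}}\lesssim|\xi|^{-1/2}.
\end{equation}
Since $e^{iS}pe^{-iS}=p-\nabla S$, it follows that for $0\leq\tau\leq\tau_1$
\[
e^{iS}H^\theta_\tau e^{-iS}=H_\tau-U_\xi-2\nabla S\cdot(p-\xi)+O(|\xi|^{-1/2}),
\]
where the last term is a multiplication operator.

Suppose that $v\in\cD$ has Fourier support in $\{|p-\xi|\leq\rho\}$, and put
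\[
J=\|\Gamma_\xi v\|+\bigl(\eps_\theta(\xi)+\rho|\xi|^{-1/2}\bigr)\|v\| .
\]
Then
\begin{equation}\label{eq:gauge}
\|(H_\tau^\theta-E)e^{-iS}v\|\leq\|(H_\tau-E)v\|+CJ .
\end{equation}
For $a=\partial_1S$ we have $\im\langle av,(H-E)v\rangle=\re\langle(\nabla a)v,pv\rangle$. Replace $p$ by $\xi$ on the right and use $2\xi\cdot\nabla a=\partial_1U_\xi-\partial_1U$. This gives
\begin{equation}\label{eq:force}
|\langle v,(\partial_1U)v\rangle|\lesssim\|v\|\bigl(\|(H-E)v\|+J\bigr).
\end{equation}
The constants in~\eqref{eq:gauge} and~\eqref{eq:force} do not depend on $\rho$ or $\xi$.

We claim that there are constants $C_\theta,r_\theta\geq1$ and a neighborhood of $\theta$, all independent of $\rho$, such that for $\xi/|\xi|$ in this neighborhood, $|\xi|\geq r_\theta\rho^2$, and $v$ as above,
\begin{equation}\label{eq:local}
\begin{aligned}
\|v\|^2&\leq C_\theta\bigl(\|(H_\tau-E)v\|^2+\|\Gamma_\xi v\|^2\bigr)\qquad(\tau_0\leq\tau\leq\tau_1),\\
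|\langle v,(\partial_1V)v\rangle|&\leq\tfrac\delta2\|v\|^2+C_\theta\bigl(\|(H-E)v\|^2+\|\Gamma_\xi v\|^2\bigr).
\end{aligned}
\end{equation}
For the second inequality, apply (M) for $V_0^\theta$, with $\delta/8$, to $e^{-iS}v$. Then use~\eqref{eq:gauge} and~\eqref{eq:force}, and make the coefficient of $\|v\|$ in $J$ small by~\eqref{eq:eps}. If $\theta_1=0$, the first inequality follows in the same way from (C). If $\theta_1\neq0$, we can arrange that $|\xi_1|\geq\rho+1$, and it follows from
\[
|\im\langle v,(H_\tau-E)v\rangle|=2\tau|\langle v,p_1v\rangle|\geq2\tau_0\|v\|^2 .
\]

\emph{Step 3: Integration over momenta.} Finitely many of the neighborhoods cover the sphere. Hence~\eqref{eq:local} holds for all $|\xi|\geq\xi_0:=r\rho^2$, with $r$ and a single constant both independent of $\rho$. Apply it to $\chi_\xi v$ for an arbitrary $v\in\cD$, using $\Gamma_\xi^2\leq\eta^2+C\1_{B_\xi}$. For $|\xi|<\xi_0$ the left sides of~\eqref{eq:local} are trivially at most $C\|\1_{B_\xi}\chi_\xi v\|^2$. By Lemma~\ref{lem:ims},
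\[
\int\langle\chi_\xi v,(\partial_1V)\chi_\xi v\rangle\,d\xi=\langle v,(\partial_1V)v\rangle+O(\rho^{-1})\|v\|^2 .
\]
Integrating in $\xi$ and using~\eqref{eq:ims}, we obtain~\eqref{eq:CQ} and~\eqref{eq:MQ}, the latter with $\delta/2$, up to an error $O(\rho^{-1}+\eta^2)\|v\|^2$. It remains to choose $\rho$ large and $\eta$ small. All the constants used are invariant under translations of $V_0$ and involve $W$ only through its norm.
\end{proof}

\subsection{The region in which the potential is averaged}
For $R\geq1$ let
\begin{equation}\label{eq:b}
b(y)=(R^6+|y|^2)^{1/6},\qquad s=x_1/b(y).
\end{equation}
When $W=0$ we also allow the choice $b\equiv R$. In both cases $b\geq R$, $|\nabla b|\leq b^{-2}$, and $|\nabla^2b|\lesssim b^{-5}$.

\begin{corollary}\label{cor:out}
Let $V=V_0+W$ with $V_0\in\cM_d$ and $W\in\cN_d$, and let $E_0>0$. There is a $C_0$ such that, for all large $R$, $|E|\leq E_0$, and $v\in\cD$,
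\begin{equation}\label{eq:Mout}
|\langle v,(\partial_1V)v\rangle|\leq\tfrac12\|v\|^2+C_0\|(H-E)v\|^2+C_0\|\1_{s\leq1}v\|^2 .
\end{equation}
Given $0<\tau_0<\tau_1$, there is a $C$ such that, for all large $R$, $|E|\leq E_0$, $\tau\in[\tau_0,\tau_1]$, and $v\in\cD$ supported in $\{s\geq1\}$,
\begin{equation}\label{eq:Cout}
\|v\|+\|p_1v\|\leq C\|(H_\tau-E)v\| .
\end{equation}
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:high} and~\eqref{eq:square} it suffices to show that, for fixed $\rho,\xi_0,\eta$, for $0\leq\tau\leq\tau_1$, and for large $R$,
\begin{equation}\label{eq:Qout}
\langle v,Qv\rangle\leq4\|\1_{s\leq1}v\|^2+O(R^{-1})\bigl(\|v\|^2+\|(H_\tau-E)v\|^2\bigr).
\end{equation}
Let $0\leq\zeta\leq1$ be a smooth function of $s$ which vanishes for $s\leq1/2$ and equals $1$ for $s\geq1$. Then $|\nabla\zeta|\lesssim R^{-1}$, so Lemma~\ref{lem:ims} gives
\[
\int\|(1-\zeta)\chi_\xi v\|^2d\xi\leq2\|\1_{s\leq1}v\|^2+O(R^{-2})\|v\|^2 .
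\]
For large $R$ we have $x_1\geq\langle\xi\rangle^4$ on $B_\xi\cap\{s\geq1/2\}$. To see this, suppose that $b(y)/2\leq x_1<\langle\xi\rangle^4$. Then $\langle\xi\rangle^4>R/2$, so $|\xi|$ is large. If $W=0$, then $B_\xi$ is empty. Otherwise $|x|\lesssim\langle\xi\rangle^{12}$, and so $\Gamma_\xi(x)\leq\eta$ by the definition of $\cN_d$ and~\eqref{eq:interp}.

Since also $x_1\geq R/2$ on this set, we have $x_1\geq(R/2)^{1/2}\langle\xi\rangle^2$ there. By~\eqref{eq:shell},
\[
\|\1_{B_\xi}\zeta\chi_\xi v\|\lesssim R^{-1/2}\bigl(\|\chi_\xi v\|+\|(H_\tau-E)\chi_\xi v\|\bigr).
\]
Squaring, integrating, and using~\eqref{eq:ims} proves~\eqref{eq:Qout}.
\end{proof}

\section{Exponentially weighted estimates}\label{sec:weight}

We keep the assumptions of Corollary~\ref{cor:out}. In this section $|E|\leq E_0$, and implicit constants are independent of $R$, $E$, and $v$.

\subsection{The weight}
Fix $0<\tau_0<\tau_1$ with $2\tau_1\geq(1+\|V\|_\infty)^2$, and let $\tau_\infty$ be either $0$ or $\tau_0$. Choose a smooth non-increasing function $\mu\geq0$ with
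\[
\mu^2=\tau_1\ \text{ on }(-\infty,2],\qquad\mu^2=\tau_0\ \text{ on }[3,5],\qquad\mu^2=\tau_\infty\ \text{ on }[6,\infty).
\]
Let $\Phi$ be the primitive of $\mu^2$ with $\Phi(s)=\tau_\infty s$ for $s\geq6$. With $b,s$ as in~\eqref{eq:b} define
\[
\phi=b\,\Phi(s),\qquad m=\mu(s),\qquad\ell=\max(b,x_1).
\]
Note that $\ell\geq R$ and $|\nabla\ell|\leq1$. If a smooth function of $s$ is locally constant outside $[1,6]$, then its first and second derivatives with respect to $x$ are $O(\ell^{-1})$.

We have $\partial_1\phi=m^2$ and $\nabla_y\phi=(\Phi(s)-s\Phi'(s))\nabla b$. The factor $\Phi-s\Phi'$ is constant for $s\leq2$ and zero for $s\geq6$. Hence $\nabla_y\phi$ and $\Delta_y\phi$ are $O(\ell^{-2})$, and
\begin{equation}\label{eq:P}
P:=e^\phi(H-E)e^{-\phi}=H-E-m^4+2i\,mp_1m+P',
\end{equation}
where $|P'v|\lesssim\ell^{-2}(|v|+|pv|)$ pointwise. For $v\in\cD$ put
\[
Y=\|\1_{s\leq4}v\|+\|\1_{s\leq4}\,p_1v\|,\qquad Z=\|\ell^{-1/2}v\|+\|\ell^{-1}pv\| .
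\]
In particular, $\|\ell^{1/2}P'v\|\lesssim Z$.

\begin{lemma}\label{lem:inner}
For large $R$ and all $v\in\cD$,
\begin{equation}\label{eq:YZ}
Z^2\lesssim\|\ell^{-1/2}v\|^2+\|v\|\|Pv\|\qquad\text{and}\qquad Y\lesssim\|Pv\|+Z .
\end{equation}
If $\tau_\infty=\tau_0$, then $\|v\|\lesssim\|Pv\|$.
\end{lemma}

\begin{proof}
We have $P=p^2+2i\nabla\phi\cdot p-x_1+O(1)$, with $\nabla\phi$ bounded and $x_1\leq\ell$. An integration by parts therefore gives
\[
\re\langle\ell^{-2}v,Pv\rangle\geq\|\ell^{-1}pv\|^2-C\|\ell^{-1}pv\|\|\ell^{-1}v\|-C\|\ell^{-1/2}v\|^2 ,
\]
which implies the first bound.

For the second, let $\eps>0$. Choose finitely many smooth functions $0\leq\zeta_j\leq1$ of $s$, supported in $s\leq5$, with sum $1$ for $s\leq4$. We require that $\zeta_0$ be supported in $s\leq2$ and the others in $s\geq1$. We also require that $|\mu^2-\tau^{(j)}|\leq\eps$ on the support of $\zeta_j$, for some $\tau^{(j)}\in[\tau_0,\tau_1]$ with $\tau^{(0)}=\tau_1$.

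Let $v_j=\zeta_jv$. Since $|[P,\zeta_j]v|\leq C_\eps\ell^{-1}(|v|+|pv|)$, formula~\eqref{eq:P} yields
\[
\bigl\|\bigl(H_{\tau^{(j)}}-E-(\tau^{(j)})^2\bigr)v_j\bigr\|\leq\|Pv\|+C_\eps Z+C\eps\bigl(\|v_j\|+\|p_1v_j\|\bigr).
\]
The left side is at least $c(\|v_j\|+\|p_1v_j\|)$, with $c>0$ independent of $\eps$ and $R$. For $j=0$ this follows from Lemma~\ref{lem:large} and~\eqref{eq:square}. For $j\neq0$ it is~\eqref{eq:Cout}, with $E_0+\tau_1^2$ in place of $E_0$. Fixing $\eps$ small and summing over $j$ gives the bound for $Y$.

If $\tau_\infty=\tau_0$, we can let the last $\zeta_j$ equal $1$ for all $s\geq4$. The same argument then gives $\|v\|\lesssim\|Pv\|+Z$. As $Z^2\lesssim R^{-1}\|v\|^2+\|v\|\|Pv\|$, the last claim follows.
\end{proof}

\subsection{Passing to a bounded weight}
The following is the main estimate of the paper.

\begin{proposition}\label{prop:main}
Let $\tau_\infty=0$ and let $\tau_0$ be sufficiently small. Then, for all large $R$ and all $v\in\cD$,
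\[
\|\1_{s\leq4}v\|^2\lesssim\|v\|\,\|Pv\| .
\]
\end{proposition}

The proof uses a bounded increasing function of $p_1$ as a multiplier. For $\kappa\geq1$ set
\[
A=p_1/\kappa,\qquad g=\langle A\rangle^{-3/4},\qquad\beta=\beta(A),\quad\text{where }\beta(t)=\int_0^t\langle t'\rangle^{-3/2}dt' .
\]
Thus $i\kappa[-x_1,\beta]=g^2$. We need the following standard commutator bounds, which are proved in the appendix.

\begin{lemma}\label{lem:comm}
For bounded functions $a(x)$ we have, with absolute constants,
\begin{align*}
\|[a,g]g^{-1}\|+\|[a,\beta]g^{-1}\|&\lesssim\kappa^{-1}\|\partial_1a\|_\infty,\\
\|g^{-1}\,i\kappa[a,\beta]\,g^{-1}+\partial_1a\|&\lesssim\kappa^{-1}\|\partial_1^2a\|_\infty .
\end{align*}
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
The parameters $\kappa$ and $\tau_0$ will be fixed before $R$. Implicit constants may depend on them, whereas $C_V$ denotes a constant depending only on $\|V\|_{W^{2,\infty}}$. We may assume that $\|Pv\|\leq\|v\|$, since otherwise the claim is trivial. Put
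\begin{gather*}
w=gv,\qquad X=\kappa\langle mv,A\beta\,mv\rangle^{1/2},\qquad N=\|w\|+X,\\
\cE=(\|v\|\|Pv\|)^{1/2},\qquad\cR=R^{-1/8}N+\cE .
\end{gather*}
Then $\|Pv\|\leq\cE$. Since $t^2\beta'(t)\leq t\beta(t)$, we also have
\begin{equation}\label{eq:X}
\|g\,p_1mv\|\leq X .
\end{equation}
We shall prove that $N\lesssim\cR$.

\emph{Step 1: The terms $Y$ and $Z$.} By H\"older's inequality in momentum space,
\[
\|\ell^{-1/2}v\|^2=\langle w,\langle A\rangle^{3/4}\ell^{-1}v\rangle\leq\|w\|\,\|\ell^{-1}v\|^{1/4}\|\langle A\rangle\ell^{-1}v\|^{3/4}\lesssim R^{-1/8}NZ .
\]
Inserting this into~\eqref{eq:YZ} we find
\begin{equation}\label{eq:YZR}
Y+Z\lesssim\cR .
\end{equation}

\emph{Step 2: The commutator.} By~\eqref{eq:P},
\[
2\kappa\im\langle\beta v,Pv\rangle=\langle v,i\kappa[H-m^4,\beta]v\rangle+4\kappa\re\langle m\beta v,p_1mv\rangle+2\kappa\im\langle\beta v,P'v\rangle .
\]
The left side is $O(\cE^2)$. We estimate the three terms on the right by Lemma~\ref{lem:comm}. The first is at least
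\[
\langle w,(1-\partial_1V)w\rangle-C_V\kappa^{-1}\|w\|^2-O(R^{-1})\|w\|^2 .
\]
By~\eqref{eq:X}, the second equals
\[
4X^2+4\kappa\re\langle g^{-1}[m,\beta]g^{-1}w,\,g\,p_1mv\rangle=4X^2+O(R^{-1})N^2 .
\]
The third is $O(\cR^2)$, because $\|\ell^{1/2}P'v\|\lesssim Z$ and $\|\ell^{-1/2}\beta v\|\lesssim Z+R^{-1}\|w\|$. Hence
\begin{equation}\label{eq:comm}
\langle w,(1-\partial_1V)w\rangle+4X^2\leq C_V\kappa^{-1}N^2+O(\cR^2).
\end{equation}

\emph{Step 3: $w$ is an approximate eigenfunction.} Again by~\eqref{eq:P},
\[
(H-E)w=[V-x_1,g]v+g(P-P')v+gm^4v-2i\,gm(p_1mv).
\]
The first term has norm at most $C_V\kappa^{-1}\|w\|$, by Lemma~\ref{lem:comm} and the explicit form of $[x_1,g]$. The second is $O(\cR)$.

For the other two, let $f$ be $v$ or $p_1mv$, so that $\|gf\|\leq N$. Let $0\leq\zeta\leq1$ be a smooth function of $s$, equal to $1$ for $s\leq3$ and to $0$ for $s\geq4$. By Lemma~\ref{lem:comm} and~\eqref{eq:YZR},
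\[
\|\zeta gf\|\leq\|\zeta f\|+O(R^{-1})N\lesssim Y+R^{-1}N\lesssim\cR .
\]
In particular, $\|\1_{s\leq1}w\|\lesssim\cR$. For $k=1,4$ we have $m^k\leq\tau_0^{k/2}+C\zeta$, and therefore
\[
\|gm^kf\|\leq\|m^kgf\|+O(R^{-1})N\leq\tau_0^{k/2}N+O(\cR).
\]
We conclude that
\[
\|(H-E)w\|\leq\eps N+O(\cR),\qquad\text{where }\eps=C_V\kappa^{-1}+\tau_0^2+2\tau_0^{1/2}.
\]

\emph{Step 4: Conclusion.} Apply~\eqref{eq:Mout} to $w\in\cD$ and insert the result into~\eqref{eq:comm}. This gives
\[
\tfrac14N^2\leq\tfrac12\|w\|^2+4X^2\leq\bigl(C_V\kappa^{-1}+2C_0\eps^2\bigr)N^2+O(\cR^2).
\]
The constant $C_0$ does not depend on $\kappa$, $\tau_0$, or $R$. We fix $\kappa$ large and $\tau_0$ small so that the bracket is at most $1/8$. Then $N\lesssim R^{-1/8}N+\cE$, so $N\lesssim\cE$ for large $R$. By~\eqref{eq:YZR}, $Y\lesssim\cE$, which proves the proposition.
\end{proof}

For $\tau_\infty=0$ we have $\phi\leq0$. Taking $v=e^\phi u$ with $u\in C_c^\infty$ and passing to the closure, we obtain
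\begin{equation}\label{eq:main}
\|\1_{x_1\leq4R}\,e^\phi u\|^2\lesssim\|e^\phi u\|\,\|e^\phi(H-E)u\|\leq\|u\|\,\|(H-E)u\|,\qquad u\in D(H).
\end{equation}

\section{The deterministic model}

\subsection{Closing the induction}

\begin{proposition}\label{prop:ind}
For every $d\geq1$, every $V\in\cM_d$ has the properties {\rm(C)} and {\rm(M)}. In particular,~\eqref{eq:ind} always holds.
\end{proposition}

\begin{proof}
By induction we may assume~\eqref{eq:ind}. We use the two preceding sections with $W=0$ and $b\equiv R$, so that $\phi$ depends only on $x_1$. All constants and thresholds for $R$ are then the same for all translates of $V$. After a translation in $x_1$ it therefore suffices to treat $E=0$.

Fix $\tau\geq0$. In view of~\eqref{eq:CQ} for $\tau>0$ and~\eqref{eq:MQ} for $\tau=0$, it is enough to prove that, for every $\eps>0$,
\begin{equation}\label{eq:goal}
\langle v,Qv\rangle\leq\eps\|v\|^2+C_\eps\|H_\tau v\|^2 .
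\end{equation}
Since $W=0$, we have $Q=q(p)$ with $q\in C_c^\infty$. Thus $[H,Q]$ is bounded, and~\eqref{eq:shell} gives $\|x_1Qv\|\lesssim\|v\|+\|H_\tau v\|$. Consequently,
\begin{equation}\label{eq:slab}
\langle v,Qv\rangle\leq\|\1_{|x_1|\leq R}v\|\,\|v\|+CR^{-1}\|v\|\bigl(\|v\|+\|H_\tau v\|\bigr),
\end{equation}
with $C$ independent of $R$.

If $\tau=0$, then~\eqref{eq:main} gives $\|\1_{|x_1|\leq R}v\|^2\leq C_R\|v\|\|Hv\|$.

If $\tau>0$, we use Lemma~\ref{lem:inner} with $\tau_\infty=\tau_0=\tau$ at energy $-\tau^2$. In this case $\phi\leq\tau x_1$ and $Pe^{\phi-\tau x_1}=e^{\phi-\tau x_1}H_\tau$. Hence $\|e^{\phi-\tau x_1}v\|\lesssim\|H_\tau v\|$, and so $\|\1_{|x_1|\leq R}v\|\leq C_R\|H_\tau v\|$.

In both cases~\eqref{eq:goal} follows from~\eqref{eq:slab} by taking $R$ large and using Young's inequality.
\end{proof}

\subsection{A criterion for uniform acceleration}
Write $\psi_t=e^{-itH}\psi$, and for a bounded operator $G$ let $G_T=T^{-1}\int_0^Te^{itH}Ge^{-itH}dt$. To pass from stationary to dynamical estimates we use, for real $\gamma\in C_c^\infty(\R)$, the vectors
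\begin{equation}\label{eq:uE}
u_E=\int\gamma(t/T)e^{itE}\psi_t\,dt,\qquad(H-E)u_E=-\frac iT\int\gamma'(t/T)e^{itE}\psi_t\,dt .
\end{equation}
By Plancherel's theorem,
\begin{equation}\label{eq:planch}
\int\langle u_E,Gu_E\rangle\,dE=2\pi\int\gamma(t/T)^2\langle\psi_t,G\psi_t\rangle\,dt,
\end{equation}
and similarly for $(H-E)u_E$.

\begin{lemma}\label{lem:acc}
Suppose that for every $\delta>0$ the inequality~\eqref{eq:MQ} holds with some $C$ and some bounded $Q\geq0$ such that $Q_T\to0$ weakly as $T\to\infty$. Then~\eqref{eq:acc} holds.
\end{lemma}

\begin{proof}
Let $\psi$ be a Schwartz function with $\|\psi\|=1$. By complex conjugation it suffices to consider $t\to+\infty$. Take $0\leq\gamma\leq1$ supported in $(0,1)$, apply~\eqref{eq:MQ} to $u_E$, and integrate in $E$. This gives
\[
\Bigl|\frac1T\int\gamma(t/T)^2\langle\psi_t,(\partial_1V)\psi_t\rangle\,dt\Bigr|\leq\delta+CT^{-2}\|\gamma'\|^2+C\langle\psi,Q_T\psi\rangle .
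\]
Letting $T\to\infty$, then $\delta\to0$, and then $\gamma\to\1_{(0,1)}$, we find $\langle\psi,(\partial_1V)_T\psi\rangle\to0$.

The space $\{\psi\in H^1:|x|\psi\in L^2\}$ is invariant under $e^{-itH}$, and on it the Heisenberg equations $\dot p=e_1-\nabla V$ and $\dot x=2p$ hold in integrated form. This is explicit for $V=0$~\cite{AH}, and follows in general from the Dyson series because $V$ acts boundedly on that space. Hence
\[
\langle\psi_t,p_1\psi_t\rangle=t+o(t),\qquad\langle\psi_t,x_1\psi_t\rangle=t^2+o(t^2).
\]
Conservation of energy now gives $\|p\psi_t\|^2=t^2+o(t^2)$. Expanding the square, we get $\|(p-te_1)\psi_t\|^2=o(t^2)$. Finally,
\[
\|(x-t^2e_1)\psi_t\|\leq\|x\psi\|+2\int_0^t\|(p-t'e_1)\psi_{t'}\|\,dt'=o(t^2).\qedhere
\]
\end{proof}

\subsection{Proof of Theorems~\ref{thm:gen} and~\ref{thm:per}}
Every compact $\cK$ lies in $\{x_1\leq4R\}$ for large $R$, and $e^\phi$ is bounded below on $\cK$. So~\eqref{eq:smooth} follows from~\eqref{eq:main}.

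Apply~\eqref{eq:smooth} to $u=(H-E-i\eps)^{-1}f$. Since $\|u\|\leq\|f\|/\eps$ and $\|(H-E)u\|\leq\|f\|$, we get $\|\1_\cK(H-E-i\eps)^{-1}\|^2\leq C/\eps$. Taking adjoints, for $\psi$ supported in $\cK$,
\[
\im\langle\psi,(H-E-i\eps)^{-1}\psi\rangle=\eps\|(H-E+i\eps)^{-1}\psi\|^2\leq C\|\psi\|^2 .
\]
Thus the spectral measure of $\psi$ has a bounded density on $(-E_0,E_0)$. Since $\cK$ and $E_0$ are arbitrary, $H$ is purely absolutely continuous.

Next we show that every $E\in\R$ is in the spectrum. Take $\theta=e_1$ in the proof of Proposition~\ref{prop:high}, so that $H^\theta=(p_1^2-x_1)+H'$ with $H'=-\Delta_y+V_0^\theta$. Fix $\eps>0$ and $E'\in\sigma(H')$. Choose a normalized $f(y)$ with $\hat f\in C_c^\infty$ and $\|(H'-E')f\|\leq\eps$. (For $d=1$, $H'$ is a number and $f=1$.) Choose also $\gamma\in C_c^\infty(\R)$ with $\|\gamma\|=1$ and $\|\gamma'\|\leq\eps$. Let $v_n(x)=a_n(x_1)f(y)$, where
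\[
\hat a_n(k)=\gamma(k-n)\,e^{-i(k^3/3-(E-E')k)} .
\]
Then $\|v_n\|=1$, $\|(H^\theta-E)v_n\|\leq2\eps$, and $\|xv_n\|=O(n^2)$. With $\xi=ne_1$ we also have $\|(p-\xi)v_n\|=O(1)$. By~\eqref{eq:S},
\[
e^{-iS}He^{iS}=H^\theta+U_\xi+2\nabla S\cdot(p-\xi)+O(n^{-1/2}).
\]
By~\eqref{eq:eps} and the definition of $\cN_d$, the bounded functions $U_\xi$ tend to zero uniformly on $|x|\leq n^3$. Hence $\|U_\xi v_n\|\to0$, and $\limsup_n\|(H-E)e^{iS}v_n\|\leq2\eps$. This proves~\eqref{eq:spec}.

If $W=0$, then Proposition~\ref{prop:ind} shows that Lemma~\ref{lem:acc} applies with $Q=0$. This completes the proof of Theorem~\ref{thm:gen}, and with it that of Theorem~\ref{thm:per}.\qed

\section{Analysis of the random model}\label{sec:ran}

Let $V_\omega$ satisfy (i)--(iii). Put $V_0=\E[V_\omega]$ and $W=V_\omega-V_0$. The function $V_0$ is periodic, so it belongs to $\cM_d$.

\subsection{Averages along lines}

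\begin{lemma}\label{lem:ld}
There is a $c>0$ such that, for all $x$, $\theta$, $L\geq1$, and $\eta>0$,
\[
\PP\bigl(|[W]_{\theta,L}(x)|>\eta\bigr)\leq4e^{-c\eta^2L},
\]
and the same holds for $\partial_1W$. Almost surely $W\in\cN_d$.
\end{lemma}

\begin{proof}
Cut $[0,L]$ into consecutive intervals of length $r_0+1$, the last possibly shorter. The integrals of $W(x+t\theta)$ over the even-numbered intervals are independent, centered, and uniformly bounded. The same is true for the odd-numbered intervals, and for $\partial_1W$. Hoeffding's inequality gives the bound.

The derivatives of $[W]_{\theta,L}(x)$ with respect to $x$, $\theta$, and $L$ are $O(1)$, $O(L)$, and $O(1/L)$, respectively. In the definition of $\cN_d$ it therefore suffices to consider integer $L$ and pairs $(x,\theta)$ in an $L^{-2}$-net, whose size is polynomial in $L$. Now take $\eta=L^{-1/4}$ and use the Borel--Cantelli lemma.
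\end{proof}

\subsection{Absence of trapped states}
The next lemma is deterministic. Its proof uses the weights on the right side of~\eqref{eq:main}.

\begin{lemma}\label{lem:trap}
Let $V\in\cM_d+\cN_d$, and let $\psi$ have bounded spectral support with respect to $H$. If
\[
\inf_{r>0}\ \liminf_{T\to\infty}\frac1T\int_{-T}^T\|\1_{|p|>r}\psi_t\|^2\,dt=0,
\]
then $\psi=0$.
\end{lemma}

\begin{proof}
Choose $E_0$ so that the spectral support of $\psi$ lies in $[-E_0+1,E_0-1]$. Given a compact $\cK$, take $\phi$ as in~\eqref{eq:main}, with $b$ as in~\eqref{eq:b} and $R$ so large that $\cK\subset\{x_1\leq4R\}$.

For each $R'$ the function $e^\phi\1_{|x_1|\leq R'}$ tends to zero at infinity, because $\Phi(0)<0$. Hence $e^\phi\1_{|x_1|\leq R'}q(p)$ is compact for $q\in C_c^\infty$. By~\eqref{eq:shell} the operator $x_1q(p)(H+i)^{-1}$ is bounded. Letting $R'\to\infty$, we see that $e^\phi q(p)(H+i)^{-1}$ is compact. As the spectrum is absolutely continuous, $\|e^\phi q(p)\psi_t\|\to0$ when $|t|\to\infty$. Taking $0\leq q\leq1$ equal to $1$ on $\{|p|\leq r\}$, we deduce from the hypothesis that
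\begin{equation}\label{eq:noflux}
\liminf_{T\to\infty}\frac1T\int_{-T}^T\|e^\phi\psi_t\|^2\,dt=0 .
\end{equation}

Let $u_E$ be as in~\eqref{eq:uE}, with $\gamma$ supported in $(-1,1)$ and equal to $1$ near $0$. By~\eqref{eq:main}, the Cauchy--Schwarz inequality, and~\eqref{eq:planch},
\[
\int_{|E|\leq E_0}\|\1_\cK u_E\|^2\,dE\lesssim\frac1T\int_{-T}^T\|e^\phi\psi_t\|^2\,dt .
\]
Moreover $u_E=\sqrt{2\pi}\,T\hat\gamma(T(H-E))\psi$, so $\int_{|E|>E_0}\|u_E\|^2dE\to0$ as $T\to\infty$. Together with~\eqref{eq:planch} and~\eqref{eq:noflux} this gives $\int_\R\|\1_\cK\psi_t\|^2dt=0$. Thus $\psi$ vanishes on $\cK$, and $\cK$ was arbitrary.
\end{proof}

\subsection{An ergodic theorem}
Call a measurable, essentially bounded family of operators $G=(G_\omega)$ on $L^2(\R^d)$ \emph{covariant} if $G_{\vartheta_n\omega}$ is the translate of $G_\omega$ by $n$, for all $n\in\Lambda$. Modulo null sets, the covariant families form a von Neumann algebra $\mathfrak A$. If $\cC$ is a fundamental cell of $\Lambda$, then
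\[
\cT(G)=\E\bigl[\Tr(\1_\cC G\1_\cC)\bigr]
\]
is a faithful normal semifinite trace on $\mathfrak A$; see, for instance,~\cite{LPV}. For $G\geq0$ and $f$ supported in one cell $\cC+n$,
\begin{equation}\label{eq:trace}
\E\bigl[\langle f,Gf\rangle\bigr]\leq\cT(G)\|f\|^2 .
\end{equation}

The operator $H$ is covariant up to additive constants, so $e^{-itH}$ is covariant up to phases. Hence $\alpha_t(G)=e^{itH}Ge^{-itH}$ is an automorphism of $\mathfrak A$. It preserves $\cT$. Indeed, for $G\geq0$ and $B=G^{1/2}e^{-itH}$, stationarity gives
\[
\cT(B^*B)=\sum_{n\in\Lambda}\E\bigl[\|\1_{\cC+n}B\1_\cC\|_{HS}^2\bigr]=\sum_{n\in\Lambda}\E\bigl[\|\1_\cC B\1_{\cC-n}\|_{HS}^2\bigr]=\cT(BB^*).
\]
We use the following special case of Yeadon's individual ergodic theorem.

\begin{theorem}[\cite{Ye}]\label{thm:ye}
Let $\alpha$ be an automorphism of a von Neumann algebra which preserves a faithful normal semifinite trace $\cT$. Let $G\geq0$ be an element of the algebra with $\cT(G)<\infty$. Then for every $\eps>0$ there is a projection $\Pi$ in the algebra with $\cT(1-\Pi)<\eps$ such that $n^{-1}\sum_{k=0}^{n-1}\Pi\alpha^k(G)\Pi$ converges in norm.
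\end{theorem}

\begin{proposition}\label{prop:erg}
If $Q\in\mathfrak A$ satisfies $0\leq Q\leq1$ and $\cT(Q)<\infty$, then almost surely $Q_T\to0$ weakly as $T\to\infty$.
\end{proposition}

\begin{proof}
Apply Theorem~\ref{thm:ye} to $\alpha_1$ and $G=Q_1$, with $\eps=2^{-j}$. By~\eqref{eq:trace}, the resulting projections $\Pi_j$ almost surely converge strongly to $1$. Since $0\leq Q_T\leq1$, it follows that almost surely $Q_T$ converges weakly to an operator $\bar Q$. The limit is covariant and satisfies $0\leq\bar Q\leq1$. It commutes with $e^{itH}$, because $\|\alpha_t(Q_T)-Q_T\|\leq2|t|/T$. By Fatou's lemma, $\cT(\bar Q)\leq\cT(Q)<\infty$.

Let $f$ be a unit vector supported in one cell. By~\eqref{eq:trace} and the invariance of $\cT$,
\[
\sup_{t\in\R}\E\bigl[\|\1_{|p|>r}\bar Qe^{-itH}f\|^2\bigr]\leq\cT(\bar Q\1_{|p|>r}\bar Q).
\]
The right side tends to zero as $r\to\infty$, by dominated convergence.

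Let $h\in C_c^\infty(\R)$ and $\psi=\bar Qh(H)f=h(H)\bar Qf$. Writing $h(H)$ as a Fourier integral and using Minkowski's inequality, we obtain
\[
\lim_{r\to\infty}\ \sup_{t\in\R}\E\bigl[\|\1_{|p|>r}\psi_t\|^2\bigr]=0 .
\]
By Fatou's lemma and Lemma~\ref{lem:ld}, the hypotheses of Lemma~\ref{lem:trap} hold almost surely. Hence $\bar Qh(H)f=0$ almost surely. Letting $h$ increase to $1$ along a sequence, and letting $f$ run through an orthonormal basis, we conclude that $\bar Q=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ran}}
By Lemma~\ref{lem:ld}, almost surely $V_\omega\in\cM_d+\cN_d$. This event does not depend on $F$, so the first assertion follows from Theorem~\ref{thm:gen}.

For the second, fix $F$, normalize it to $e_1$, and let $\delta>0$. By (i), the constants in Proposition~\ref{prop:high} can be chosen independent of $\omega$. The operator $Q$ in~\eqref{eq:Q} is then covariant. The formula for the kernel of $\chi_\xi$ and Lemma~\ref{lem:ld} give, with some $c'>0$,
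\[
\cT(Q)\lesssim\int\sup_x\PP(x\in B_\xi)\,d\xi\lesssim\xi_0^d+\int e^{-c'\sqrt{|\xi|}}\,d\xi<\infty .
\]
By Proposition~\ref{prop:erg}, $Q_T\to0$ weakly almost surely. Using a sequence $\delta\to0$, we see that almost surely the hypothesis of Lemma~\ref{lem:acc} holds. This proves~\eqref{eq:acc}.\qed

\appendix

\section{Commutators with functions of the momentum}

We prove Lemma~\ref{lem:comm} by the Helffer--Sj\"ostrand formula, in the form given in~\cite[Appendix C]{DG} and~\cite{GJ}. Suppose that $|f^{(k)}(t)|\lesssim_k\langle t\rangle^{-k}$ for all $k\geq0$. An almost analytic extension of $f$ provides a complex measure $\nu$ on $\mathbb C$, with density $O(|\im z|^3\langle z\rangle^{-4})$, such that
\[
[a,f(A)]=\int[a,r_z]\,d\nu(z),\qquad f'(A)=-\int r_z^2\,d\nu(z),\qquad r_z=(A-z)^{-1}.
\]
This applies to the functions defining $g$ and $\beta$.

\begin{proof}[Proof of Lemma~\ref{lem:comm}]
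We have
\[
[a,r_z]=-i\kappa^{-1}r_z(\partial_1a)r_z,\qquad\|r_z\|\leq|\im z|^{-1},\qquad\|g^{-1}r_z\|\lesssim\langle z\rangle^{3/4}|\im z|^{-1}.
\]
The first bound follows because $\langle z\rangle^{-9/4}$ is integrable on $\mathbb C$. Commuting once more, with $f=\beta$, gives
\[
i\kappa[a,\beta]=-g^2\,\partial_1a-i\kappa^{-1}\int r_z^2(\partial_1^2a)r_z\,d\nu(z).
\]
After multiplication by $g^{-1}$ on both sides, the last term has norm $\lesssim\kappa^{-1}\|\partial_1^2a\|_\infty$, because $\langle z\rangle^{-5/2}$ is integrable. Finally, $g(\partial_1a)g^{-1}-\partial_1a=[g,\partial_1a]g^{-1}$ is controlled by the first bound.
\end{proof}

\end{document}
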